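# Turaev–Viro theory at generic $q$ and the topological invariance of the 3D index

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Turaev–Viro sum of $U_q(\mathfrak{sl}_2)$ at generic $q$ converges only on special triangulations, so Pachner moves do not show that it is an invariant. We prove that it is the Euler characteristic of a bigraded homology theory defined without a triangulation. For manifolds with torus boundary, this categorifies the 3D index of Dimofte, Gaiotto and Gukov. It proves the conjecture that all 1-efficient triangulations of a manifold have the same index, for all charges, and it proves Weyl symmetry at each cusp. We also obtain $q$-series invariants of all compact orientable hyperbolic 3-manifolds with non-empty totally geodesic boundary.

## 1. Introduction

### 1.1 The problem and previous results

Kitaev's lattice model for a semisimple Hopf algebra is the Hamiltonian form of a Turaev–Viro theory [BK]. Spies [Sp] constructed its analogue for a Poisson–Lie group $G$ and related it to the moduli space of flat $D(G)$-bundles, the phase space of Chern–Simons theory for the double of $G$. This raises the question whether the corresponding three-dimensional quantum theory exists.

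The basic case is $G=SU(2)$ and $D(G)=SL_2(\mathbb C)$, the gauge group of hyperbolic geometry and of three-dimensional gravity. The natural candidate is the Turaev–Viro sum of $U_q(\mathfrak{sl}_2)$ with $q$ generic. This sum is infinite.

An ideal triangulation is **1-efficient** if every closed connected embedded normal surface with $\chi\ge0$ is a vertex-linking torus. The following is known.

- Frohman and Kania-Bartoszynska [FK] proved that the sum, suitably renormalized, converges on such triangulations.
- For torus boundary, Garoufalidis and van der Veen [GV] identified the result with the **3D index** of [DGG]. Physics predicts that this index is a topological invariant.
- The index converges exactly on 1-efficient triangulations. It is unchanged by a 2–3 or 0–2 move between two of them [Ga, GHRS]. Restricting to triangulations derived from the Epstein–Penner decomposition gives an invariant of cusped hyperbolic manifolds [GHRS].
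- For triangulations with a strict angle structure, the index can be read off from the meromorphic invariant of Garoufalidis and Kashaev [GK].

Invariance in general has remained open; see [GHHR, §5] and [CHR, §1]. The difficulty is that a sequence of moves between two 1-efficient triangulations may pass through triangulations on which the sum diverges.

Separately, Hogancamp, Rose and Wedrich [HRW] categorified the two-dimensional part of Turaev–Viro theory and conjectured an extension to 3-manifolds.

### 1.2 Results

Let $M$ be a compact connected oriented 3-manifold and $\gamma\subset\partial M$ a multicurve. Let
$$\mathcal H(M;\gamma)=\bigoplus_{d,j}\mathcal H_{d,j}(M;\gamma)$$
be the Morrison–Walker blob homology [MW] of Bar-Natan's dotted surfaces [BN] with boundary $\gamma$, recalled in §2. Here $d$ is the homological degree and $j$ the $q$-degree. No triangulation enters the definition. The homology splits into summands $\mathcal H^\alpha$ according to the class $\alpha\in H_2(M,\partial M;\mathbb Z/2)$ of the surface.

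Suppose that $\partial M$ consists of tori $\partial_1,\dots,\partial_r$, with $r\geq1$. Represent $\beta\in H_1(\partial M;\mathbb Z)$ by a multicurve $\gamma$ with $k_i\ge0$ coherently oriented parallel essential components on $\partial_i$.

Write a collar of $\partial_i$ as $S^1\times(\text{annulus})$, with the components of $\gamma$ as circle fibres. A crossingless annular $(k_i,k_i)$-tangle $D$ acts on $\mathcal H(M;\gamma)$ by gluing on the surface $S^1\times D$. This preserves both gradings. We define:

- $\Omega_i$ is the rotation by one strand if $k_i>0$. If $k_i=0$, it adds a boundary-parallel torus.
- $\mathcal N$ is the sum, over all $i$, of the images of tangles with fewer than $k_i$ through strands. Put $\overline{\mathcal H}=\mathcal H/\mathcal N$.
- $\operatorname{rk}$ is the rank over $\mathbb C[\Omega_1,\dots,\Omega_r]$.

Let $I^\alpha_{\mathcal T}(\beta)$ be the 3D index in the general form of [GHHR], recalled in §7. It is a series in $Q^{1/2}$, and we set $Q^{1/2}=-q$.

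**Theorem A.** *For every 1-efficient ideal triangulation $\mathcal T$ of such a manifold $M$,*
$$I^\alpha_{\mathcal T}(\beta)=\sum_{d,j}(-1)^dq^j\operatorname{rk}\overline{\mathcal H}{}^{\,\alpha}_{d,j}(M;\gamma).$$
*For each $j$, the ranks are finite and almost all zero.*

The right side does not involve $\mathcal T$. Reversing $\gamma$ on $\partial_i$ replaces $\Omega_i$ by its inverse, which does not change ranks. Hence:

**Corollary.** *All 1-efficient triangulations of $M$ have the same 3D index. The index is unchanged if the component of $\beta$ on any one cusp is negated.*

**Theorem B.** *Suppose that $\partial M$ is non-empty and has no torus components. Let $\mathcal T$ be a 1-efficient ideal triangulation, and let $\gamma$ have no contractible components. Then $\bigoplus_d\mathcal H_{d,j}(M;\gamma)$ is finite-dimensional for every $j$ and zero for $j\ll0$. The series*
$$Z(M;\gamma)=\sum_{d,j}(-1)^dq^j\dim\mathcal H_{d,j}(M;\gamma)$$
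*equals the generic-$q$ Turaev–Viro sum $\sum_nw(n)$ of §4. In particular, that sum is independent of $\mathcal T$.*

Every compact orientable hyperbolic 3-manifold with non-empty totally geodesic boundary has such a triangulation [La, §2].

The function $Z(M;-)$ is invariant under isotopy in the closed surface $\partial M$, and a contractible circle multiplies it by $q+q^{-1}$. In the string-net description of Kitaev models, these are the conditions defining a ground state. Thus $M$ determines a (distributional) ground state of the generic-$q$ model on $\partial M$.

**Method.** A triangulation filters the chain complex by intersection numbers with its edges. The graded pieces categorify the Turaev–Viro weights, and their $q$-degrees are controlled by normal surfaces. Two triangulations therefore give two spectral sequences converging to the same homology, and no sequence of moves between them is needed.

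The homology is also defined for closed manifolds, but we do not prove finiteness there. The Poisson model is motivation and is not used in the proofs.

## 2. The chain complex

Complexes are over $\mathbb C$. They carry a second grading, called the *degree*, which the differential preserves. The shift $q^i$ raises the degree by $i$, and $[1]$ is the homological shift.

Write $C\ge m$ if the homology of $C$ vanishes in degrees below $m$. Call $C$ *finite* if $C\ge m$ for some $m$ and its total homology in each degree is finite-dimensional. It then has an Euler characteristic $\chi_q(C)\in\mathbb Z((q))$.

An object is *built from* given objects if it is obtained from them by homological shifts, sums, cones and increasing unions, up to equivalence. These operations preserve a bound $\geq m$.

### 2.1 Blob homology

A *field* on a compact PL manifold of dimension at most 3 is a properly embedded submanifold of codimension one. In dimension 3 it may carry dots, and its degree is $-\chi+2\,\#\text{dots}$. The local relations in a ball are Bar-Natan's [BN, §11.2]:

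- An undotted sphere is $0$, and a once-dotted sphere is $1$.
- Two dots on one component give $0$.
- A neck equals the sum of the two ways of compressing it and dotting one side.

Let $\mathcal B(M;\gamma)$ be the blob complex of this system, with homology $\mathcal H(M;\gamma)$. In homological degree $d$ it is spanned by fields with $d$ nested or disjoint balls, the innermost balls carrying local relations. We use the following results of [MW].

**(B1)** The complex is functorial for homeomorphisms, takes disjoint unions to tensor products, and has associative gluing maps. Its $H_0$ is the skein module, here the one of Asaeda and Frohman [AF].

**(B2)** For a ball, the complex is equivalent to its $H_0$. Here this is $V^{\otimes\pi_0\gamma}$, where $V=q^{-1}\mathbb C[x]/(x^2)$ and $\deg x=2$.

**(B3)** (Gluing theorem, [MW, §7.2].) Let $Y$ be a surface with $2h$ marked boundary points. The fields on $Y$ form an $A_\infty$ category with $\mathcal C(Y)(a,b)=q^h\mathcal B(Y\times I;a,b)$. If $Y\subset\partial M_1$, then $\mathcal B(M_1;-)$ is a module over this category, and
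$$\mathcal B(M_1\cup_YM_2)\simeq q^h\,\mathcal B(M_1)\otimes^L_{\mathcal C(Y)}\mathcal B(M_2).$$

The shifts account for the Euler characteristic of the $h$ arcs being glued. All these structures come from gluing fields, so they are compatible with further gluing. As usual, we replace $A_\infty$ structures by strictly unital dg structures and compute derived tensor products by normalized bar complexes. Reflection of $I$ identifies $\mathcal C(Y)$ with its opposite.

In $H_0\mathcal C(Y)$, isotopic objects are isomorphic, and a contractible circle is isomorphic to $q^{-1}\emptyset\oplus q\emptyset$. We therefore keep only one object in each isotopy class without contractible circles.

By (B2), the category of a disc is Bar-Natan's category. So complexes of planar tangles may be inserted into discs in $\partial M$.

### 2.2 Adding one object to a category

Let $\mathcal C$ be a dg category with objects $\mathcal J\sqcup\{z\}$. For a covariant module $X$, put
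$$\bar X=\operatorname{Cone}\big(\mathcal C(-,z)\otimes^L_{\mathcal J}X\to X(z)\big).$$
Define $\bar Y$ similarly for a contravariant module $Y$. Let $\bar A$ be $\bar X$ for $X=\mathcal C(z,-)$, and let $\bar A^+=\operatorname{Cone}(\mathbb C\,\mathrm{id}_z\to\bar A)$.

**Lemma 1.**

(a) *The cone $G$ of $Y\otimes^L_{\mathcal J}X\to Y\otimes^L_{\mathcal C}X$ has an exhaustive filtration with quotients*
$$\bar Y\otimes(\bar A^+[1])^{\otimes p}\otimes\bar X,\qquad p\ge0.$$
*If $\bar X,\bar Y,\bar A$ are finite and $\bar A^+\ge1$, then $G$ is finite and $\chi_q(G)=\chi_q(\bar Y)\chi_q(\bar X)/\chi_q(\bar A)$.*

(b) *Suppose that $z\to\bar z$ is a map of twisted complexes whose cone is built from degree shifts of objects of $\mathcal J$, and that $\mathcal C(u,\bar z)\simeq0$ for all $u\in\mathcal J$. Then $\bar X\simeq X(\bar z)$.*

*Both descriptions are natural for functors preserving $\mathcal J$ and $z$, together with compatible maps of modules and of the complexes $\bar z$.*

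*Proof.* (a) The cone is spanned by the bar chains in which $z$ occurs. Filter by the number $p+1$ of occurrences, and cut each chain at them. The end segments form $\bar X$ and $\bar Y$. Each inner segment forms $\bar A^+[1]$. The Euler characteristic is then a geometric series.

(b) The functor $u\mapsto\operatorname{Cone}(\mathcal C(-,u)\otimes^L_{\mathcal J}X\to X(u))$ vanishes on $\mathcal J$. So it has the same value on $z$ and $\bar z$, and its value on $\bar z$ is $X(\bar z)$. ∎

For a tensor product of categories, we use one bar complex for each factor and apply the lemma to each.

## 3. Planar networks

### 3.1 Projectors

Let $e_i$ be the Temperley–Lieb generators on $n$ strands, and let $\sigma_i=\operatorname{Cone}(qe_i\to1)$ be the cone of the saddle. Define
$$P_n=\bigcup_{L\ge0}(\sigma_1\cdots\sigma_{n-1})^L .$$
Its terms are $q^{|w|}w$, where $w$ runs over the finite subwords of $(e_1\cdots e_{n-1})^\infty$. There are evident inclusions $1\subset P_n$ and $P_n\sqcup1\subset P_{n+1}\supset1\sqcup P_n$.

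We use Rozansky's theorem [R1] (see also [CK]):

- Composing $P_n$ with a *turnback*, an arc joining two adjacent endpoints, gives a contractible complex.
- $P_n$ is equivalent to a complex with finitely many terms in each degree, all non-negative. Its Euler characteristic is the Jones–Wenzl idempotent, expanded in $q$.

The first property implies that $P_n$ *absorbs* any projector placed on consecutive strands entering it.

A *network* $N$ is a crossingless diagram on $S^2$ with boxes containing projectors. Applying (B2) gives a finite complex $\langle N\rangle$. Its Euler characteristic is the usual evaluation with loop value $[2]=q+q^{-1}$. Let $b(N)$ be the number of circles obtained when every box is replaced by the identity.

A *state* $w$ is a choice of word in each box. Let $|w|$ be its total length and $\#w$ its number of circles. Inserting one letter changes $\#w$ by one. So whenever $w'$ is obtained from $w$ by deleting letters,
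$$\text{the term of }w\text{ lies in degrees}\ \ge|w|-\#w\ \ge|w'|-\#w'. \tag{3.1}$$
In particular, $\langle N\rangle\ge-b(N)$.

For a Temperley–Lieb diagram $T$ without circles, let $\ell(T)$ be half the sum of the horizontal distances between the ends of its arcs. A word $w$ has total horizontal length $2|w|$, and each of its circles uses at least $2$. Therefore, if $w$ is $T$ together with some circles,
$$q^{|w|}w\ \text{ is a sum of objects }q^iT\text{ with }i\ge\ell(T). \tag{3.2}$$

### 3.2 The three basic networks

The circle of colour $n$ satisfies $\langle N\rangle\ge-n$ and has Euler characteristic $[n+1]$.

A triple $(a,b,c)$ is *admissible* if $a+b+c=2h$ is even and the triangle inequalities hold. Its theta network has $b(N)=h$. Put $\Theta=q^h\langle N\rangle$. Any single letter joins two different circles. So by (3.1), the part of $\Theta$ in degrees $\le0$ is spanned by the union of undotted discs. The quotient $\Theta^+$ by this line satisfies $\Theta^+\ge1$.

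The six colours of an admissible tetrahedral network are the edge weights of a unique combination of normal discs in a tetrahedron with triangle numbers $t_1,\dots,t_4\ge0$, quadrilateral numbers $x_1,x_2,x_3\ge0$, and $\min x_l=0$. Put
$$s=\sum t_i+\sum x_l,\qquad\delta=x_1x_2+x_2x_3+x_3x_1.$$

**Lemma 2.** *A tetrahedral network satisfies $b(N)\le s$ and $\langle N\rangle\ge-s+\delta$.*

*Proof.* Name the opposite pairs of colours so that $e+f\ge a+c\ge b+d$. Then
$$2s=a+b+c+d,\qquad \delta=xy,\qquad 2x=e+f-a-c,\qquad 2y=e+f-b-d.$$
The sphere is the union of two squares with sides $a,b,c,d$. In the first square, the box $f$ joins $\{a,b\}$ to $\{c,d\}$. In the second, the box $e$ joins $\{a,d\}$ to $\{b,c\}$. Two matchings of $2s$ points form at most $s$ circles, so $b(N)\le s$.

Expand $P_f$ into terms $q^iT$ using (3.2). The same count, with (3.1), shows that each resulting network is $\ge\ell(T)-s$. It remains to prove $\ell(T)\ge xy$ whenever that network is not contractible.

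To avoid turnbacks on $a,b,c,d$, the diagram $T$ must consist of $k$ nested arcs between $a$ and $b$, $k$ nested arcs between $c$ and $d$, and $f-2k$ through strands. The centres of the two nests are $y-x$ apart. So $y-x$ through strands are displaced by $2k$, and
$$\ell(T)=k^2+k(y-x).$$

The first square now contains a matching with no arc returning to its own side. It has no $b$–$d$ arcs, because $a+c\ge b+d$. It has $f-2k$ arcs from $\{a,b\}$ to $\{c,d\}$. Counting endpoints on $a$ and $c$, the number of arcs from $\{a,d\}$ to $\{b,c\}$ is
$$a+c-(f-2k)=e+2(k-x).$$
If $k<x$, this is less than $e$. Then every term of the remaining expansions has a turnback on $P_e$, and the network is contractible. So $k\ge x$, and $\ell(T)\ge xy$. ∎

### 3.3 Adding a circle

The next two lemmas are variants of results of Cooper–Krushkal [CK], Armond [Ar] and Rozansky [R2]. We give proofs because we need them for specific maps. Let $\operatorname{tr}$ denote closure of the last strand.

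**Lemma 3.** *Let $\iota_n:q^{-1}P_{n-1}\to\operatorname{tr}P_n$ be the birth of an undotted circle, followed by $P_{n-1}\sqcup1\subset P_n$. Its cone is built from the $q^iP_{n-1}$ with $i\ge2n-1$.*

*Proof.* For $n=1$ this follows from $V=q^{-1}\mathbb C\oplus q\mathbb C$. Assume it for $n$. Put
$$P=P_n\sqcup1,\qquad U=Pe_nP,\qquad W=P\sigma_nP.$$
We have $PTP\simeq0$ unless $T$ is $1$ or $e_n$. So by (3.2), the cone of $P\to PP_{n+1}P\simeq P_{n+1}$ is built from the $q^iU$ with $i\ge1$. Multiplying by $W$, the cone of $W\to WP_{n+1}\simeq P_{n+1}$ is built from the $q^iWU$ with $i\ge1$.

Now $WU$ is the cone of the saddle map $qPe_nPe_nP\to U$. The tangle $e_nPe_n$ is $\operatorname{tr}P_n$ placed beside a cup and a cap. So $\iota_n$ induces a map $U\to qPe_nPe_nP$. This map is a section, because a birth followed by a saddle is the identity.

Hence $WU$ is a homological shift of the cone of this section. By induction it is built from the $q^iU$ with $i\ge2n$. So the cone of $W\to P_{n+1}$ is built from the $q^iU$ with $i\ge2n+1$.

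Finally take traces. We have $\operatorname{tr}U\simeq P_n$. The birth map $q^{-1}P_n\to\operatorname{tr}W$ is an equivalence, because the saddle in $\operatorname{tr}\sigma_n$ projects isomorphically onto the summand in which the circle is dotted. ∎

**Lemma 4.** *Let $C_0,\dots,C_m$ be consecutive parallel circles in the identity state of a network $N'$, with $C_0$ bounding an empty disc. Suppose they pass once through each of the same boxes $B_1,\dots,B_k$, in cyclic order, where $k\geq1$. Let $N$ be obtained by deleting $C_0$. Then the map*
$$q^{-1}\langle N\rangle\to\langle N'\rangle$$
*given by the birth of $C_0$ and the inclusions of projectors has cone $\ge2m-b(N')$.*

*Proof.* Create $C_0$ and enlarge $B_1$ to contain it. By Lemma 3 and (3.1), this step has cone $\ge 2m-b(N')$.

Now enlarge $B_2,\dots,B_k$ in turn. The cone at $B_l$ is built from words in that box containing the letter that joins $C_0$ to $C_1$.

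Suppose such a word omits the letter joining $C_u$ to $C_{u+1}$, for some $1\le u<m$. Its part on $C_0,\dots,C_u$ is then a separate non-empty word, and so has a turnback. This turnback runs into the enlarged box $B_{l-1}$, so the term is contractible.

Every other word contains a letter in each of the $m$ gaps. Keeping one letter per gap joins $m+1$ circles into one. By (3.1), the term is $\ge m-(b(N')-m)$. ∎

## 4. The state sum as a spectral sequence

Let $\mathcal T$ be any ideal triangulation of $M$. Let $K$ be the dual spine and $\pi:\partial M\to K$ the collapse. Assume that $\gamma$ has no contractible components and that $\pi(\gamma)$ is in general position.

Subdivide $K$ along $\pi(\gamma)$, as for the augmented spines of [FK]. The resulting cell structure has vertices $v$, edges $f$ and disc regions $R$. It thickens to a handle decomposition of $M$ in which $\gamma$ misses the 2-handles.

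A *colouring* assigns an integer $n_R\ge0$ to each region. Give the attaching annulus of $R$ the colour $n_R$, and give $\gamma$ the colour $1$. Each 1-handle then carries three coloured strips, forming a theta network. Each 0-handle carries a tetrahedral network. The colouring is *admissible* if all the triples are.

For admissible $n$, let $\theta_f$ and $\mathrm{Tet}_v$ be the evaluations of these networks, and put
$$w(n)=\prod_R[n_R+1]\prod_f\theta_f^{-1}\prod_v\mathrm{Tet}_v,$$
$$\chi(n)=\sum_Rn_R-\sum_fh_f+\sum_vs_v,\qquad\delta(n)=\sum_v\delta_v.$$
Thus $w(n)$ is the Turaev–Viro weight. Write $|n|=\sum_R n_R$.

**Proposition 5.** *Up to equivalence, $\mathcal B(M;\gamma)$ has an exhaustive filtration $F_0\subset F_1\subset\cdots$ with*
$$F_p/F_{p-1}=\bigoplus_{|n|=p}G(n).$$
*If $n$ is not admissible, then $G(n)\simeq0$. Otherwise $G(n)$ is finite,*
$$\chi_qG(n)=w(n),\qquad\text{and}\qquad G(n)\ge-\chi(n)+\delta(n).$$

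*Proof.* **Step 1: handlebodies.** Let $L$ be a union of 0- and 1-handles with disjoint coloured strips on its boundary, at most three along each 1-handle. A strip of colour $m$ stands for $m$ parallel curves with a projector inserted. By absorption, we may put a projector on each strip in every handle it visits.

Apply (B3) along the discs where the 1-handles meet the 0-handles. Such a disc has three bundles of $a,b,c$ boundary points. Let $\mathcal J$ consist of the matchings with an arc returning to its own bundle. These contain turnbacks, so the modules on both sides vanish on $\mathcal J$.

If $(a,b,c)$ is not admissible, there are no other objects, and $\mathcal B(L)\simeq0$. Otherwise there is exactly one other matching $z$. Let $\bar z$ be $z$ with a projector on each bundle. It satisfies the hypotheses of Lemma 1(b), and $\bar A=\Theta$. Hence $\mathcal B(L)$ has a filtration with quotients
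$$\bigotimes_v\langle N_v\rangle\otimes\bigotimes_f\Big(q^{h_f}\Theta_f\otimes(\Theta_f^+[1])^{\otimes p_f}\otimes(\Theta_f^+[1])^{\otimes p'_f}\Big), \tag{4.1}$$
where $N_v$ is the network on the 0-handle $v$. So $\mathcal B(L)$ is finite, with Euler characteristic $\prod_v\chi_q\langle N_v\rangle\prod_f\theta_f^{-1}$.

**Step 2: annuli.** The category of an annulus has objects $z^m$, consisting of $m$ parallel cores. Apply Lemma 1 to the full subcategory on $z^0,\dots,z^m$, with $\mathcal J=\{z^0,\dots,z^{m-1}\}$.

The annular closure $\bar z$ of $P_m$ satisfies both hypotheses of Lemma 1(b). First, the closure of a non-empty word has fewer than $m$ essential circles. Second, $\mathcal C(z^l,\bar z)$ is the complex of a solid torus with two longitudinal bundles, of sizes $l$ and $m$. If $l<m$, every matching in a meridian disc has a turnback on $P_m$. So this complex is acyclic, as in Step 1.

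It follows that $\bar A_m$ is the complex of a solid torus with two strips of colour $m$. Decompose this solid torus into one 0-handle and one 1-handle, each carrying the theta network $(m,m,0)$. Formula (4.1) shows that
$$\bar A_m\text{ is finite},\qquad\chi_q(\bar A_m)=1,\qquad\bar A_m^+\ge1.$$
For the module $Y$ of a 2-handle, $\bar Y_m$ is the circle network of colour $m$.

**Step 3: assembly.** Let $L$ be the union of the 0- and 1-handles of $M$. Apply (B3) along all attaching annuli, with one bar complex for each region.

Assign to a bar chain the colouring $n$ for which $n_R$ is the largest exponent of $z$ occurring at $R$. The differential does not increase any $n_R$. This defines the filtration and the complexes $G(n)$.

By Lemma 1, $G(n)$ has a filtration with quotients
$$\mathcal B(L;n)\otimes\bigotimes_R\Big((\bar A_{n_R}^+[1])^{\otimes p_R}\otimes\bar Y_{n_R}\Big), \tag{4.2}$$
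where $\mathcal B(L;n)$ is the coloured handlebody complex of Step 1. All the claims now follow from (4.1), Step 2 and Lemma 2. ∎

The mod 2 class of a surface with boundary $\gamma$ is determined by the parities of its intersections with the cocores of the 2-handles. So the filtration respects the splitting by $\alpha$, and $G(n)$ belongs to the class determined by $n \bmod 2$. We suppress $\alpha$ in §§5 and 6, where all arguments apply to each summand.

## 5. Finiteness

### 5.1 The vertices created by $\gamma$

In an admissible colouring, the colours on the two sides of an arc of $\pi(\gamma)$ differ by one. Call a new vertex *coherent* if the larger colour stays on the same side of $\gamma$ as $\gamma$ passes through it. There are two types of new vertex.

**Type I.** Here $\pi(\gamma)$ crosses an edge of $K$. The four triples are $(A,B,C)$, $(A',B',C)$, $(A,A',1)$ and $(B,B',1)$.

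- In the coherent case, say $A'=A+1$ and $B'=B+1$, the boxes $A$ and $B$ are absorbed. This leaves the theta network $(A',B',C)$, and $2s=A'+B'+C$.
- Otherwise $2s=A+B+C$ and $\delta=(A+B-C)/2$.

**Type II.** Here two arcs of $\pi(\gamma)$, coming from opposite sides of a 2-cell, cross.

- In the coherent case the four colours are $m,m+1,m+2,m+1$. Absorption leaves the circle of colour $m+2$, and $s=m+2$.
- Otherwise the colours are $m,m+1,m,m+1$. Then $s=m+1$ and $\delta=m$.

For a torus component $\partial_i$, let $v_i(R)\in\{0,1,2\}$ be the number of sides of $R$ facing $\partial_i$. Let $\Lambda=\sum\mathbb Zv_i$. Adding $v_i$ preserves admissibility. It increases each $n_R$, $h_f$ and $s_v$ by the number of preimages of that cell in $\partial_i$. Since $\chi(\partial_i)=0$,
$$\chi(n+v_i)=\chi(n). \tag{5.1}$$

### 5.2 Consequences of 1-efficiency

**Lemma 6.** *If $\mathcal T$ is 1-efficient, then for each $j$ the admissible colourings with $-\chi(n)+\delta(n)\le j$ lie in finitely many cosets of $\Lambda$.*

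*Proof.* Within one 2-cell of $K$, the colours differ by a bounded amount. So the normal coordinates $(t,x)$ at the original vertices satisfy the normal surface matching equations up to bounded errors. Likewise, $\chi(n)$ differs by a bounded amount from the usual linear Euler characteristic of these coordinates.

Subtract torus vertex links until some triangle coordinate vanishes at each torus component. Call the resulting vector $u(n)$. It determines the coset of $n$ up to finitely many choices. So it suffices to bound $u(n)$.

Suppose $|u(n)|\to\infty$ along a sequence. A subsequence of $u(n)/|u(n)|$ converges to a non-zero, non-negative solution $u$ of the matching equations. It has a vanishing triangle coordinate at each torus component.

Since $\chi(n)\ge-j$, we have $\chi(u)\ge0$. Also $\delta(n)\le j+\chi(n)=O(|u(n)|)$, while each $\delta_v$ is quadratic. So $u$ has at most one quadrilateral type in each tetrahedron.

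The solutions with $\chi\ge0$ and support contained in that of $u$ form a rational cone. This cone therefore has a non-zero integer point. That point is an embedded normal surface with $\chi\ge0$ and no vertex-linking torus components. One of its components contradicts 1-efficiency. ∎

**Proof of Theorem B.** Here $\Lambda=0$. By Lemma 6 and Proposition 5, only finitely many $G(n)$ have homology in degrees $\le j$, and each is finite. So in each degree the spectral sequence of the filtration has a finite-dimensional first page. It converges to $\mathcal H(M;\gamma)$, because the filtration is exhaustive and bounded below. The Euler characteristic is the same on every page. ∎

## 6. Torus boundary

We now use the hypotheses and notation of Theorem A.

### 6.1 The collar operators

In the collar of $\partial_i$, take the union of the vertical annuli over $\gamma$ and one horizontal torus. Given $\epsilon\in\{\pm\}^{k_i}$, smooth the $k_i$ double circles as follows. At a circle with sign $+$, join the horizontal sheet on the left to the outer boundary. At a circle with sign $-$, use the sheet on the right.

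Let $\tau_{i,\epsilon}$ be the resulting operator, and put $\tau_i=\sum_\epsilon\tau_{i,\epsilon}$. Then:

- $\tau_{i,+\cdots+}=\Omega_i$. This fixes the direction of the rotation.
- If $k_i>0$, then $\tau_{i,-\cdots-}=\Omega_i^{-1}$.
- If $\epsilon$ is not constant, the image of $\tau_{i,\epsilon}$ lies in $\mathcal N$.

The handle decomposition extends across the collar. Suppose a surface in the collar meets the extended cocore of $R$ transversely in $u_R$ points. Gluing it on sends $z^m$ to $z^{m+u_R}$, so it raises the filtration by at most $\sum u_R$.

For $\tau_{i,\epsilon}$ we have $u=v_i$. So these operators act on the spectral sequence and induce maps $G(n)\to G(n+v_i)$. Operators at different cusps commute.

Say that $n$ has *sign $\epsilon$ on $\partial_i$* if, along each component of $\gamma$ on $\partial_i$, the larger colour is always on the side specified by $\epsilon$. Call $n$ *positive* if it has sign $+\cdots+$ on every cusp. These conditions depend only on the coset of $n$.

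Fix a degree $j$, and let $H(n)$ be the total homology of $G(n)$ in that degree.

**Proposition 7.** *There is an $m$ such that the following hold whenever $n-mv_i$ is admissible.*

(a) *If $n$ has no sign on $\partial_i$, then $H(n)=0$.*

(b) *If $n$ has sign $\epsilon$ on $\partial_i$, then $\tau_{i,\epsilon}$ and $\tau_i$ are isomorphisms $H(n)\to H(n+v_i)$. For $\epsilon'\ne\epsilon$, a power of $\tau_{i,\epsilon'}$ annihilates $H(n)$.*

*Proof.* By Lemma 6 only finitely many cosets matter. By (5.1), $\chi(n)$ is bounded on them. Choose $m>0$ larger than $j+\chi(n)$ for all these cosets.

(a) Some vertex on $\gamma\cap\partial_i$ is incoherent. By §5.1 it has $\delta_v\ge m$. So $G(n)\ge m-\chi(n)>j$.

(b) First consider $\tau_{i,\epsilon}$. On each disc of Step 1 in §4, it preserves $\mathcal J$ and takes the distinguished matching for $n$ to the one for $n+v_i$. So by naturality in Lemma 1, it respects the filtrations (4.1) and (4.2) and acts factor by factor. The same holds for the filtration (4.1) of each $\bar A_{n_R}$.

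On each factor, the map is a composite of one map for each piece of $\partial_i$ that the handle meets. There are two cases.

- If the piece misses $\gamma$, the map is the birth of a circle followed by inclusions of projectors.
- If the piece meets $\gamma$, the collar surface consists of two discs. One is attached along an arc and gives an isotopy. The other gives a birth. After deleting the absorbed boxes on the side with the smaller colours, we again have a birth followed by inclusions.

In both cases at least $m$ circles run parallel to the new one, because $n-mv_i$ is admissible. So Lemma 4 applies. The cone of each factor map exceeds the basic bound for that factor, namely $-s_v$, $-h_f$ or $-n_R$, by at least $2m$. The quotient by the identity in $\Theta^+$ or $\bar A^+$ does not change the cone.

With the shifts in (4.1), the basic bounds add up to $-\chi(n)$. So on every quotient (4.2), the cone of $\tau_{i,\epsilon}$ is $\ge2m-\chi(n)>j$. Thus $\tau_{i,\epsilon}$ is a quasi-isomorphism in degree $j$ on these quotients, and hence on $G(n)$.

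Now let $\epsilon'\ne\epsilon$. Choose a disc met by a component of $\gamma$ at which the signs differ. In its distinguished matching, $\gamma$ is joined to the larger bundle. The smoothing $\epsilon'$ joins that endpoint to the larger bundle again, creating a turnback.

So every object is sent into $\mathcal J$. The map on $\mathcal B(L;n)$ therefore factors through an acyclic complex, and $\tau_{i,\epsilon'}$ is zero on the homology of each quotient (4.2).

It follows that $\tau_i$ agrees there with $\tau_{i,\epsilon}$, so $\tau_i$ is an isomorphism too. It also follows that $\tau_{i,\epsilon'}$ lowers the filtration of $H(n)$ by $\sum p_R$. Only $\sum p_R\le j+\chi(n)$ contributes in degree $j$, so a power of $\tau_{i,\epsilon'}$ vanishes. ∎

### 6.2 Ranks in the spectral sequence

In degree $j$, the first page is $E^1=\bigoplus_nH(n)$.

Within one coset of $\Lambda\cong\mathbb Z^r$, the admissible colourings form an upward-closed set. This set is bounded below, because triangle coordinates are non-negative. By Dickson's lemma it has finitely many minimal elements. So Lemma 6 and Proposition 7 show that $E^1$ is finitely generated over $\mathbb C[\tau_1,\dots,\tau_r]$.

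This ring is Noetherian, so the increasing chain of boundary submodules of $E^1$ stabilizes. The spectral sequence therefore stops at a finite page, which is $\operatorname{gr}\mathcal H_{*,j}$. In particular, this module is finitely generated over $\mathbb C[\tau_1,\dots,\tau_r]$.

Now take ranks over $\mathbb C[\Omega_1,\dots,\Omega_r]$. By Proposition 7, a positive coset contributes the eventual value of $\dim H(n+m\sum_i v_i)$ as $m\to\infty$. Every other coset contributes zero. Rank is additive, so its alternating sum is the same on all pages. We obtain
$$\sum_{d,j}(-1)^dq^j\operatorname{rk}\operatorname{gr}\mathcal H_{d,j}
=\sum_{\text{positive cosets }[n]}\ \lim_{m\to\infty}w\Big(n+m\sum_iv_i\Big). \tag{6.1}$$

The left side still involves the filtration. The next lemma removes it.

**Lemma 8.** $\operatorname{rk}\operatorname{gr}\mathcal H_{d,j}=\operatorname{rk}\overline{\mathcal H}_{d,j}$.

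*Proof.* Drop the indices, and give $\mathcal N$ and $\overline{\mathcal H}$ the induced filtrations.

We first show that $\operatorname{rk}\operatorname{gr}\mathcal N=0$. Let $D$ be a tangle at $\partial_i$ with at most $k_i-2$ through strands. Since $\Omega_i^{k_i}$ is a full twist, $\Omega_i^{k_iL}D$ is isotopic to a tangle meeting each radial segment in at most $(k_i-2)L+O(1)$ points.

There are $|v_i|$ cocore ends on $\partial_i$. So this tangle raises the filtration by at most $(k_i-2)L|v_i|+O(1)$. On the associated graded module, however, $\Omega_i^{k_iL}$ has filtration degree $k_iL|v_i|$. The difference tends to infinity with $L$. Hence a high power of $\Omega_1\cdots\Omega_r$ annihilates the leading term of any given element of $\mathcal N$.

It remains to compare $\overline{\mathcal H}$ with $\operatorname{gr}\overline{\mathcal H}$. Let $\rho$ be the number of cusps with $k_i>0$. On $\overline{\mathcal H}$ we have $\tau_i=\Omega_i+\Omega_i^{-1}$ at these cusps, and $\tau_i=\Omega_i$ at the others.

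So the rank of $\overline{\mathcal H}$ over $\mathbb C[\tau_1,\dots,\tau_r]$ is $2^\rho\operatorname{rk}\overline{\mathcal H}$. The finitely generated module $\operatorname{gr}\overline{\mathcal H}$ has the same rank over this ring, since both ranks are determined by the growth of $\dim F_p\overline{\mathcal H}$.

On $\operatorname{gr}\overline{\mathcal H}$, the operators induced by $\Omega_i$ and $\Omega_i^{-1}$ both have filtration degree $|v_i|>0$. Their product is therefore zero, and their sum is $\tau_i$. After inverting all $\tau_i$, the module splits into $2^\rho$ summands, one for each choice of signs in $\tau_i=\Omega_i^{\pm1}$.

The rank of a summand is the rank of $\operatorname{gr}\overline{\mathcal H}$ over the chosen operators. It is at most $\operatorname{rk}\overline{\mathcal H}$, because independent homogeneous elements have independent lifts. These $2^\rho$ ranks add up to $2^\rho\operatorname{rk}\overline{\mathcal H}$, so each equals $\operatorname{rk}\overline{\mathcal H}$. Taking all signs positive proves the lemma. ∎

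## 7. Identification with the 3D index

It remains to identify the right side of (6.1) with the 3D index. This is essentially the computation of [FK, GV]. We include it to fix the normalization for all charges.

### 7.1 The definition

We follow [GHHR, §§4, 6–8]. Real solutions of the quadrilateral matching equations are spanned by three kinds of vectors.

- The edge solution $\mathbf E_e$ counts, for each quadrilateral type, the edges in the class $e$ that it faces.
- The tetrahedral solution $\mathbf T_\Delta$ is $(1,1,1)$ in $\Delta$ and zero elsewhere.
- The peripheral solution $\mathbf M_\gamma$ counts, with signs, the corners cut off by an oriented essential normal multicurve $\gamma\subset\partial M$.

The formal Euler characteristic and the boundary map are linear, with
$$\chi(\mathbf E_e)=-2,\quad\chi(\mathbf T_\Delta)=-1,\quad\chi(\mathbf M_\gamma)=0,\quad\partial\mathbf M_\gamma=2[\gamma].$$
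The kernel of $\partial$ is spanned by the $\mathbf E_e$ and $\mathbf T_\Delta$. We orient $\partial M$ so that left turns count positively in $\mathbf M_\gamma$. The other convention only inverts the $\Omega_i$ with $k_i>0$.

The index is
$$I^\alpha_{\mathcal T}(\beta)=\sum_Sq^{-\chi(S)}\prod_\Delta J(S_\Delta). \tag{7.1}$$
The sum runs over integer solutions $S$, modulo tetrahedral solutions, whose spun normal surface has boundary $\beta$ and mod 2 class $\alpha$.

Put $Q=q^2$ and $(Q)_n=\prod_{i=1}^n(1-Q^i)$. By [GV], for $\min x_l=0$ the tetrahedron index is
$$J(x)=(-q)^{\delta}(Q)_\infty\sum_{k\ge0}\frac{(-1)^kQ^{k(3k+1)/2+k(x_1+x_2+x_3)}}{(Q)_{k+x_1}(Q)_{k+x_2}(Q)_{k+x_3}}.$$

### 7.2 Limits of the weights

For loop value $[2]$, the standard evaluations [KL] are
$$\theta(a,b,c)=\frac{[h+1]!\,[h-a]!\,[h-b]!\,[h-c]!}{[a]!\,[b]!\,[c]!},$$
$$\mathrm{Tet}=\frac{\prod_{i,l}[t_i+x_l]!}{\prod_{\text{six colours }u}[u]!}\ \sum_{k=0}^{\min t_i}\frac{(-1)^{\delta+k}[s-k+1]!}{\prod_i[t_i-k]!\prod_l[x_l+k]!}.$$

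Substitute $[n]!=q^{-n(n-1)/2}(Q)_n/(1-Q)^n$. The $k$-th term of $\mathrm{Tet}$, including the prefactor, then starts in degree $-s+\delta+k(3k+1)+2k\sum x_l$. As all triangle numbers tend to infinity, we get
$$q^n[n+1]\to\frac1{1-Q},\qquad q^h\theta\to\frac{(Q)_\infty}{1-Q},\qquad q^s\mathrm{Tet}\to\frac{(Q)_\infty^2}{1-Q}J(x).$$

For a positive colouring, §5.1 shows that every new cell inside an original 2-cell carries a circle network. Every new cell inside an original edge carries a theta network. Their factors enter with alternating exponents, so the subdivision does not change the product of the limits.

If $\mathcal T$ has $N$ tetrahedra, it has $2N$ faces and $N$ edges. The constant factors therefore cancel:
$$\lim_{m\to\infty}w\Big(n+m\sum_iv_i\Big)=q^{-\chi(n)}\prod_\Delta J(x_\Delta). \tag{7.2}$$

### 7.3 Colourings and spun normal classes

**Lemma 9.** *Taking quadrilateral coordinates, $n\mapsto S(n)$, is a bijection from positive cosets to integer solutions with boundary $[\gamma]$, modulo tetrahedral solutions. It preserves the mod 2 class, and $\chi(S(n))=\chi(n)$.*

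*Proof.* Modulo $\Lambda$, we can ignore the inequalities in the definition of admissibility. A positive colouring is then an integer function on the regions that satisfies the parity conditions and increases by one on crossing $\gamma$ from right to left.

The numbers $n_R,h_f,s_v$ define a function on the cells of $K$, which counts sheets. By §5.1 it takes its larger value along $\gamma$. Its alternating sum over the cells is $\chi(n)$.

Moving an arc of $\gamma$ across a small bigon in $\partial M$ adds or removes one sheet over a half-open bigon. This changes only triangle coordinates. It preserves $\chi(n)$, since the alternating count of cells in a half-open bigon is zero. The same holds if we let $\gamma$ cross itself.

We may therefore assume that $\gamma$ runs just to the left of its normal path in the trivalent graph dual to the triangulation of $\partial M$. Let $n_e$ be the colour at the centre of the 2-cell dual to $e$. In the thin strips between $\gamma$ and the path, the colour is one smaller.

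In a tetrahedron $\Delta$, put $y_\Delta=\frac12\sum t_i+\sum x_l$. If $u_l,u'_l$ are the weights of the two edges facing the $l$-th quadrilateral type, then
$$x_l=y_\Delta-\tfrac12(u_l+u_l').$$
A left turn of the path lowers the weight of the edge it turns around. A right turn lowers the weights of the other two edges at that ideal vertex. Hence
$$S(n)=-\frac12\sum_en_e\mathbf E_e+\sum_\Delta y_\Delta\mathbf T_\Delta+\frac12\sum_{\text{right turns}}\mathbf T_\Delta+\frac12\mathbf M_\gamma. \tag{7.3}$$
So $S(n)$ is a solution with boundary $[\gamma]$. If there are $\nu$ right turns, then
$$\chi(S(n))=\sum_en_e-\sum_\Delta y_\Delta-\nu/2.$$

We compute $\chi(n)$ over the original cells of $K$.

- There are $\nu$ strips, so the open 2-cells contribute $\sum n_e-\nu$.
- An open edge contributes minus half the sum of its two end values of $h$, plus $\frac12$ for each crossing with $\gamma$. There are $\nu$ crossings in total.
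- At a vertex, $s_\Delta$ minus half the sum of the four adjacent values of $h$ equals $-y_\Delta$.

These contributions add up to $\chi(S(n))$.

Two colourings with the same $S$ differ by a solution of the matching equations without quadrilaterals. Such a solution lies in $\Lambda$. This proves injectivity.

Conversely, let $S$ be an integer solution with boundary $[\gamma]$. Then $S-\frac12\mathbf M_\gamma\in\ker\partial$. So by (7.3), $S$ is the quadrilateral vector of a real-valued colouring with the required jumps. Its triangle coordinates satisfy the matching equations up to integers. They are therefore congruent modulo $\mathbb Z$ on each cusp. Subtracting real multiples of the $v_i$ makes them integers, which proves surjectivity.

Finally, the sheets of $n$ form a compact part of the possibly singular spun normal surface of $S(n)$, and the rest lies in the cusps. So the mod 2 classes agree. ∎

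**Proof of Theorem A.** By Lemma 9 and (7.2), the right side of (6.1), restricted to the class $\alpha$, is the sum (7.1). By Lemma 8, the left side is the series in Theorem A. The finiteness of the ranks was established in §6.2. ∎

**Remark.** The higher homology is essential. The figure-eight knot complement has $I^0(0)=1-2q^2-3q^4+\cdots$ [GHHR, §4]. By Theorem A, its homology in odd homological degrees has rank at least $2$ in degree $2$, and rank at least $3$ in degree $4$. The skein module $\mathcal H_{0,*}$ alone could not produce these negative coefficients.
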